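\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\real}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The Sharp Rate for the Periodic Bernoulli Problem]{The Sharp Convergence Rate for Minimizers of the Bernoulli Free Boundary Problem in Periodic Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider minimizers of the Alt--Caffarelli energy with $\e$-periodic coefficients. When the homogenized minimizer is regular and nondegenerate we prove, in every dimension, that the free boundaries converge in Hausdorff distance at the rate $\e|\log\e|^2$. An example in the plane shows that both logarithms are needed.
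\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the one-phase free boundary energy
\begin{equation}\label{e.J}
J_\e(u)=\int_U a(\tfrac x\e)\grad u\cdot\grad u+Q(\tfrac x\e)^2\one_{\{u>0\}}\,dx,
\end{equation}
minimized over $u\in H^1(U)$ with $u=g$ on $\partial U$. The domain $U\subset\real^d$, $d\geq2$, is bounded or exterior and has smooth compact boundary, and $g$ is smooth and positive. The matrix $a$ is symmetric, uniformly elliptic and H\"older continuous, and $Q$ is measurable and lies between two positive constants. Both are periodic with respect to a lattice $\mathcal Z$. By changing variables linearly and multiplying $u$ by a constant we arrange that the homogenized matrix of $a$ is the identity and that $Q^2$ has mean one. The homogenized energy is then the functional of Alt and Caffarelli \cite{AC},
\[ J_0(u)=\int_U|\grad u|^2+\one_{\{u>0\}}\,dx. \]
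Minimizers $u_\e$ of $J_\e$ converge, along subsequences, to minimizers $u_0$ of $J_0$. We ask how fast the free boundary $\Gamma_\e=U\cap\partial\{u_\e>0\}$ approaches $\Gamma_0=U\cap\partial\{u_0>0\}$.

The energy \eqref{e.J} is a standard model for the contact line of a drop on a patterned surface. Its homogenization was studied by Caffarelli and Lee \cite{CL} and by Feldman \cite{F1}. A basic feature is pinning: solutions of the Euler--Lagrange equation can have a whole interval of effective slopes, and they need not converge to critical points of $J_0$. Any rate of convergence must therefore come from minimality. Large scale regularity and algebraic error estimates for minimizers were developed by Feldman \cite{F2,F3}, see also Abedin and Feldman \cite{AF} for two phases. To our knowledge the optimal rate for the free boundary has remained open, even for $a=I$ and $d=2$.

We need two hypotheses on the limit. A minimizer $u_0$ of $J_0$ is \emph{regular} if $\Omega_0=\{u_0>0\}$ is a smooth bounded open set with boundary $\partial U\cup\Gamma_0$ and $\Gamma_0\neq\emptyset$. Then $u_0$ is harmonic in $\Omega_0$ and $|\grad u_0|=1$ on $\Gamma_0$. Let $\nu$ be the outer normal of $\Omega_0$ and let $\kappa=\operatorname{div}_{\Gamma_0}\nu$ be the mean curvature. We call $u_0$ \emph{nondegenerate} if the linearized problem
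\begin{equation}\label{e.lin}
\left\{\begin{aligned}
&-\Delta\varphi=f&&\text{in }\Omega_0,\\
&\varphi=0&&\text{on }\partial U,\\
&\partial_\nu\varphi+\kappa\varphi=0&&\text{on }\Gamma_0
\end{aligned}\right.
\end{equation}
has only the zero solution when $f=0$. This is automatic if $\kappa\geq0$.

\begin{thm}\label{main1}
Let $u_0$ be a regular and nondegenerate minimizer of $J_0$. There are $\delta>0$ and $C\geq1$ such that, if $\e\leq\delta$ and $u_\e$ is a minimizer of $J_\e$ with $\|u_\e-u_0\|_{L^\infty(U)}\leq\delta$, then
\[ d_H(\Gamma_\e,\Gamma_0)+\|u_\e-u_0\|_{L^\infty(U)}\leq C\e|\log\e|^2. \]
Moreover $\|u_\e-u_0\|_{L^q(U)}\leq C_q\,\e|\log\e|$ for $1\leq q<\infty$.
\end{thm}

The closeness assumption only serves to select the limit. If $J_0$ has a single minimizer, the assumption holds for every $u_\e$ once $\e$ is small. For example, all the hypotheses are met when $U$ is the exterior of a smooth convex body and $g$ is constant, since the solution is then unique and has a smooth convex free boundary, see \cite{HS}. No curvature or Diophantine condition is imposed on $\Gamma_0$, which may contain flat pieces with rational normal.

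The square of the logarithm is not an artifact of the proof. It appears in every nontrivial laminar medium, for the simplest possible data.

\begin{thm}\label{main2}
Let $d=2$, $a=I$, $U=\{|x|>1/e\}$ and $g=1$, so that $u_0=(-\log|x|)_+$. Suppose that $Q=Q(x_2)$ is $1$-periodic and not a.e.\ constant. There is $c>0$ such that, for all small $\e$, some minimizer of $J_\e$ satisfies
\[ d_H(\Gamma_\e,\Gamma_0)\geq c\,\e|\log\e|^2. \]
\end{thm}

Let us compare with the approach of \cite{F2,F3}, where rates are obtained by comparing $J_\e$ with $J_0$. The two energies differ at order $\e$, because of a boundary layer along the free boundary, while moving a smooth free boundary by a distance $M$ costs only $M^2$. Such a comparison cannot locate $\Gamma_\e$ more precisely than $\e^{1/2}$. We compare $u_\e$ instead with its own lattice translates, so that the boundary layer energy cancels without ever being computed. The outcome is that $u_\e$ is \emph{almost stationary} for $J_0$, with an error which is nearly linear in $\e$. We then linearize. This last step borrows from Allard's treatment of stationary varifolds \cite{Al}, and uses a touching argument in the spirit of De Silva \cite{DS}.

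We do not treat singular or degenerate limits. We prove optimality only in the plane, and we do not know whether the logarithm in the $L^q$ estimate is needed.

\subsection{Notation}
Constants $C,c>0$ depend only on $d,a,Q,\mathcal Z,U,g,u_0$ and may change from line to line. We write $A\lesssim B$, or $A=O(B)$, for $|A|\leq CB$. For a periodic $f$ we denote the mean by $\langle f\rangle$ and put $f^\e(x)=f(x/\e)$. A \emph{cell} is a translate of a fundamental parallelepiped of $\e\mathcal Z$ by a vector of $\e\mathcal Z$. Repeated indices are summed. Throughout,
\[ \ell=\log\tfrac1\e,\qquad L=\grad\cdot(a^\e\grad\,\cdot\,),\qquad e(w)=a^\e\grad w\cdot\grad w+(Q^\e)^2\one_{\{w>0\}}. \]
We drop the index of the minimizer and write $u=u_\e$, $\Omega=\{u>0\}$, $\Gamma=\Gamma_\e$ and $\rho=\dist(\cdot,\Gamma)$.

\section{Explanation of the two logarithms}\label{sec: outline}

This section is heuristic and is not used in the proofs.

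Suppose that we translate $u$ by a lattice vector $\e k$ inside a ball of radius $r$ centered on $\Gamma$, and leave it unchanged far from the ball. The microstructure of the free boundary is preserved except along a set of codimension two, where a step of height $\e$ is created. Like a dislocation, the step costs $\e^2\ell$ per unit of $(d-2)$-dimensional area. The work done by the macroscopic force $|\grad u|^2-1$ is $\e$ times the integral of that force over $\Gamma\cap B_r$. By minimality the mean force at scale $r$ is at most of order $\e\ell/r$. The linearized problem \eqref{e.lin} is of order one on $\Gamma_0$, so each dyadic scale displaces the free boundary by at most $\e\ell$. There are $\ell$ scales.

All of these contributions have the same sign near a rational normal. A free boundary making a small angle $\theta$ with a rational hyperplane is a staircase with terraces of width $\e/|\theta|$. Its boundary layer energy per unit area exceeds that of a single terrace by about $\e|\theta|\log(1/|\theta|)$. This is the law of Read and Shockley \cite{RS}, here for the contact line elasticity of Joanny and de Gennes \cite{JG}. On a circle $\theta$ is the arclength $s$ measured from the rational point. The resulting force has size $\e/|s|$, and integrating it against the kernel $\log(1/|s|)$ over $\e^{1/2}<|s|<1$ gives $\e\ell^2$.

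Section~\ref{sec: background} collects background results. The bound on the force is proved in Section~\ref{sec: stationarity} and the sum over scales is carried out in Section~\ref{sec: rate}. Section~\ref{sec: example} contains the example.

\section{Background Results}\label{sec: background}

\subsection{Linear homogenization}
Let $\chi_j\in C^1$ be the periodic correctors and put $b_j=a(e_j+\grad\chi_j)$. The fields $b_j$ are divergence free. By our normalization
\[ \langle b_j\rangle=e_j,\qquad \langle b_i\cdot(e_j+\grad\chi_j)\rangle=\delta_{ij}, \]
and $b_j-e_j$ is the divergence of a bounded periodic skew-symmetric matrix $S_j$, see \cite{Sh}. We use the following results of Avellaneda and Lin \cite{AL}. If $Lw=0$ in $B_r(x)$ then $|\grad w(x)|\lesssim r^{-1}\sup_{B_r(x)}|w|$. The corresponding estimate holds up to a smooth boundary carrying smooth data. Finally, if $h$ is harmonic and smooth up to the boundary of a smooth bounded domain, the solution of $Lw=0$ with the same boundary values satisfies $|w-h|\leq C(h)\e$.

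\begin{lem}\label{lem: avg}
\textup{(i)} Let $f$ be bounded and periodic and let $r\geq\e$. Let $\phi$ be supported in a ball of radius $Cr$, with $|\phi|\leq A$. Suppose that $\phi$ is $A/r$-Lipschitz on each cell, apart from cells of total volume $O(\e r^{d-1})$. Then
\[ \int(f^\e-\langle f\rangle)\phi=O(A\e r^{d-1}\|f\|_\infty). \]
\textup{(ii)} If $w,\phi$ are Lipschitz and $\phi$ has compact support, then
\[ \int\phi\,(b_j^\e-e_j)\cdot\grad w=O(\e\|\grad w\|_\infty\|\grad\phi\|_{L^1}). \]
\end{lem}
\begin{proof}
For (i), subtract a constant from $\phi$ on each good cell. For (ii), integrate by parts once. The second derivatives of $w$ drop out because $S_j$ is skew-symmetric.
\end{proof}

\subsection{Uniform estimates for minimizers}
A minimizer satisfies $0\leq u\leq\max g$, it is continuous, and $\mu=Lu$ is a nonnegative measure carried by $\Gamma$. The following bounds are the analogues of those in \cite{AC}, see also \cite{F2,F3}. A proof is included in Appendix~\ref{sec: A}.

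\begin{lem}\label{lem: uniform}
If $y\in\overline\Omega$ and $B_r(y)\subset U$ then $\sup_{B_r(y)}u\geq cr$. If $\dist(\Gamma,\partial U)\geq c$, then $|\grad u|\leq C$ in $U$, and for all balls of radius $r\leq C$ and all $0<s\leq r$,
\begin{equation}\label{e.strip}
\mu(B_r)\lesssim r^{d-1},\qquad |B_r\cap\{\rho<s\}|\lesssim sr^{d-1}.
\end{equation}
\end{lem}

We also use two known qualitative facts.
\begin{enumerate}
\item[(A)] If $\e_n\to0$, a locally uniform limit of functions minimizing $J_{\e_n}$ against compactly supported perturbations minimizes $J_0$ in the same sense. The coefficients may be translated arbitrarily along the sequence. This is the usual consequence of $\Gamma$-convergence, see \cite{F2} for a quantitative form.
\item[(B)] Let $w$ minimize $J_0$ near $0\in\partial\{w>0\}$, and let $|n|=1$ and $0<\tau<1$. Then neither $w\geq(1+\tau)(x\cdot n)_+$ nor $w\leq(1-\tau)(x\cdot n)_+$ holds in a neighborhood of $0$. This is the viscosity property of minimizers \cite[Chapter 7]{V}.
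\end{enumerate}

Testing $\mu$ with $\e\chi_j^\e Y_j$, for a Lipschitz vector field $Y$ with compact support in $U$, and then using Lemma~\ref{lem: avg}(ii), we obtain the flux estimate
\begin{equation}\label{e.flux}
\int(a^\e\grad u-\grad u)\cdot Y=O\Big(\e\|\grad Y\|_{L^1}+\e\int|Y|\,d\mu\Big).
\end{equation}

\subsection{The distance to the limit}
From now on $u$ and $u_0$ are as in Theorem~\ref{main1}, with $\delta$ small. The surface $\Gamma_0$ is analytic \cite{KN}, so $u_0|_{\Omega_0}$ has a harmonic extension $h$ across it. Fix a small $r_0>0$ such that $h$ is defined on the closure of the tubular neighborhood $N=\{\dist(\cdot,\Gamma_0)<100r_0\}\Subset U$ and its derivative along the inner normals of $\Gamma_0$ lies in $[\frac12,2]$ there. Put
\[ \Omega'=\Omega_0\cup N,\qquad p=\grad h,\qquad v=u-h. \]

\begin{lem}\label{lem: trap}
We have $\Omega\subset\Omega'$ and $m:=\max_\Gamma|h|\lesssim\delta$. There is $C_0\geq1$ such that, with $M=m+C_0\e$,
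\begin{equation}\label{e.trap}
(h-M)_+\leq u\leq(h+M)_+\quad\text{in }\Omega'.
\end{equation}
In particular $|v|\leq M$ in $\Omega$, $\|u-u_0\|_{L^\infty}\leq M$, the sets $\Gamma$ and $\Omega\triangle\Omega_0$ lie in $\{|h|\leq M\}$, and $d_H(\Gamma,\Gamma_0)\lesssim M$.
\end{lem}
\begin{proof}
We have $u>0$ where $u_0>\delta$. By the first part of Lemma~\ref{lem: uniform}, $u=0$ at distance more than $C\delta$ from $\Omega_0$. This gives the first claims. Let $Lw=0$ in $\Omega'$ with $w=h$ on $\partial\Omega'$, so that $|w-h|\lesssim\e$. The maximum principle for $u-w$ in $\Omega$ gives $|v|\leq m+C\e$ there. The boundary of $\Omega_0\setminus\Omega$ lies in $\Gamma\cup\Gamma_0$, so $h\leq m$ on that set. This proves \eqref{e.trap}. Finally, by \eqref{e.trap} each normal line of $\Gamma_0$ meets $\Gamma$ within distance $CM$ of its foot.
\end{proof}

Our goal is the bound $M\lesssim\e\ell^2$.

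\section{Almost stationarity}\label{sec: stationarity}

In this section $B_r=B_r(x_0)$ with $x_0\in\Gamma_0$ and $\Lambda_0M\leq r\leq2r_0$, where $\Lambda_0$ is a large constant. Thus $u\lesssim r$ and $\rho\lesssim r$ in $B_{4r}$. A \emph{test function of scale $r$} is a function $\zeta\in C^3$, supported in such a ball $B_r$, with $|\grad^j\zeta|\leq r^{-j}$ for $0\leq j\leq3$. Define the linear operator
\begin{equation}\label{e.F}
F[\zeta]=\grad\cdot\big(\zeta(1+|p|^{-2})p\big)+2h\Delta\zeta.
\end{equation}

\begin{prop}\label{prop: stat}
For every test function $\zeta$ of scale $r\leq r_0$,
\[ \Big|2\int_\Omega v\Delta\zeta+\int_\Omega F[\zeta]\Big|\lesssim\Big(\e\ell+\frac{M^2}{r}\Big)r^{d-2}. \]
\end{prop}

The proof rests on two lemmas.

\subsection{Comparison with lattice translates}
Fix a basis of $\mathcal Z$ and let $k$ or $-k$ be one of its vectors. Write $u'=u(\cdot-\e k)$ and $z=u'-u$. For Lipschitz $\psi$ supported in $B_r$ put
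\[ \mathcal D_k(\psi)=\int\big(\psi(\cdot+\e k)-\psi\big)e(u)+2z\,a^\e\grad u\cdot\grad\psi. \]
This is a discrete version of the inner variation along $\psi k$.

\begin{lem}\label{lem: discrete}
If $\zeta\geq0$ is a test function of scale $r$, then $\mathcal D_k(\zeta)\geq-C\e^2\ell\,r^{d-2}$.
\end{lem}
\begin{proof}
We have $|z|\lesssim\e$ and $|\grad z|\lesssim1$. If $\rho(x)\geq4|k|\e$ then $Lz=0$ in $B_{\rho(x)/2}(x)$, by periodicity. So the interior gradient estimate gives
\begin{equation}\label{e.gradz}
|\grad z|\lesssim\frac{\e}{\rho+\e}\quad\text{in }B_r.
\end{equation}

Let $0\leq\psi\leq1$ be Lipschitz and supported in $B_r$, and take $w=(1-\psi)u+\psi u'$ as a competitor. Since $\grad w=(1-\psi)\grad u+\psi\grad u'+z\grad\psi$, convexity gives
\begin{align*}
a^\e\grad w\cdot\grad w\leq{}&(1-\psi)a^\e\grad u\cdot\grad u+\psi a^\e\grad u'\cdot\grad u'+2z\,a^\e\grad u\cdot\grad\psi\\
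&+C\e|\grad z||\grad\psi|+C\e^2|\grad\psi|^2.
\end{align*}
Also $\one_{\{w>0\}}=(1-\psi)\one_{\{u>0\}}+\psi\one_{\{u'>0\}}$ outside the set $Z(\psi)=\{0<\psi<1,\ \rho\leq|k|\e\}$. By periodicity $e(u')=e(u)(\cdot-\e k)$. Minimality of $u$ and \eqref{e.gradz} therefore imply
\begin{equation}\label{e.onestep}
-\mathcal D_k(\psi)\leq C\e^2\int\Big(\frac{|\grad\psi|}{\rho+\e}+|\grad\psi|^2\Big)+C|Z(\psi)|.
\end{equation}

The choice $\psi=\zeta$ would make the last term too large. We write $\zeta$ instead as an average of functions which, near $\Gamma$, take the values $0$ and $1$ outside a thin core. Dividing by $2$, assume $\zeta\leq\frac12$. Let
\[ \omega=\zeta\,\frac{\rho+\e}{C_1r}, \]
with $C_1$ so large that $\omega\leq\zeta$. For $0<t<1$ define
\[ \psi_t=\Theta\Big(\frac{\zeta-t}{\omega}\Big),\qquad\Theta(s)=\min\big\{1,\tfrac12(1+s)_+\big\}, \]
with $\psi_t=0$ where $\zeta=0$. The function $\psi_t$ vanishes where $\zeta\leq t/2$, so it is Lipschitz. Since $[\zeta-\omega,\zeta+\omega]\subset[0,1]$, we have $\int_0^1\psi_t\,dt=\zeta$.

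A nonnegative $C^2$ function obeys $|\grad\zeta|^2\leq2\zeta\|\grad^2\zeta\|_\infty$. Hence $G:=|\grad\zeta|+|\grad\omega|\lesssim\zeta^{1/2}/r$. As $|\grad\psi_t|\leq(G/2\omega)\one_{\{|\zeta-t|<\omega\}}$, we get, at almost every point where $\zeta>0$,
\[ \int_0^1|\grad\psi_t|\,dt\lesssim\frac1r,\qquad\int_0^1|\grad\psi_t|^2\,dt\leq\frac{G^2}{2\omega}\lesssim\frac1{r(\rho+\e)},\qquad\int_0^1\one_{\{0<\psi_t<1\}}\,dt=2\omega. \]
Apply \eqref{e.onestep} to $\psi_t$ and integrate in $t$. Because $\mathcal D_k$ is linear,
\[ -\mathcal D_k(\zeta)\leq\frac{C\e^2}{r}\int_{B_r}\frac{dx}{\rho+\e}+\frac{C\e}r\,|B_r\cap\{\rho\leq|k|\e\}|. \]
By \eqref{e.strip} the integral is $O(r^{d-1}\ell)$ and the volume is $O(\e r^{d-1})$.
\end{proof}

\subsection{A Caccioppoli inequality}
Let $h_\e=h+\e\chi_j^\e p_j$ and $P=(e_j+(\grad\chi_j)^\e)p_j$. Then $\grad h_\e=P+O(\e)$ and $a^\e P=b_j^\e p_j$. For Lipschitz $w\geq0$ we have, almost everywhere,
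\begin{equation}\label{e.split}
e(w)=R(w)+2a^\e P\cdot\grad w+\one_{\{w>0\}}\big((Q^\e)^2-a^\e P\cdot P\big),
\end{equation}
where $R(w)=\one_{\{w>0\}}\,a^\e(\grad w-P)\cdot(\grad w-P)$.

\begin{lem}\label{lem: cacc}
We have $\displaystyle\int_{\Omega\cap B_{2r}}|\grad u-P|^2\lesssim\e r^{d-1}+M^2r^{d-2}$.
\end{lem}
\begin{proof}
Since $\e\leq M$, \eqref{e.trap} remains true with $h_\e$ in place of $h$ and some $M'\lesssim M$ in place of $M$. Let $0\leq\phi\leq1$ be smooth, with $\phi=0$ in $B_{2r}$, $\phi=1$ outside $B_{3r}$ and $|\grad\phi|\lesssim1/r$. Use the competitor
\[ w=\max\big\{(h_\e-M'\phi)_+,\ \min\{u,(h_\e+M'\phi)_+\}\big\}, \]
which equals $u$ outside $B_{3r}$ and $(h_\e)_+$ in $B_{2r}$. At each point $w$ is one of $0$, $u$ and $h_\e\pm M'\phi$. So in $B_{3r}$
\[ R(w)\leq R(u)\one_{B_{3r}\setminus B_{2r}}+CM^2/r^2. \]
By minimality and \eqref{e.split},
\begin{align*}
\int_{B_{2r}}R(u)\leq CM^2r^{d-2}&+2\int a^\e P\cdot\grad(w-u)\\
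&+\int(\one_{\{w>0\}}-\one_\Omega)\big((Q^\e)^2-a^\e P\cdot P\big).
\end{align*}
By Lemma~\ref{lem: avg}(ii) the first integral on the right is $\int p\cdot\grad(w-u)+O(\e r^{d-1})$, and $\int p\cdot\grad(w-u)=0$ since $h$ is harmonic.

For the second integral, a cell on which one of the two indicators is not constant either meets $\Gamma$ or lies in one of the sets $\{|h\pm M'\phi|\leq C\e\}$. For $\Lambda_0$ large, the derivatives of $h\pm M'\phi$ along the inner normals of $\Gamma_0$ are at least $\frac14$. Together with \eqref{e.strip}, this shows that such cells have total volume $O(\e r^{d-1})$. By Lemma~\ref{lem: avg}(i) we may replace $(Q^\e)^2-a^\e P\cdot P$ by $1-|p|^2$, at the cost of $O(\e r^{d-1})$. The two indicators differ only in $B_{3r}\cap\{|h|\leq CM\}$. This set has volume $O(Mr^{d-1})$, and on it $1-|p|^2=O(M)$.
\end{proof}

\subsection{Linearization}
\begin{proof}[Proof of Proposition~\ref{prop: stat}]
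Write $A\approx B$ if $A-B=O((\e+M^2/r)r^{d-2})$. Let $\zeta$ be a test function of scale $r$, and put $E=\grad u-P$. We compute the two parts of $\e^{-1}\mathcal D_k(\zeta)$.

The difference quotient of $\zeta$ is $\partial_k\zeta+O(\e r^{-2})$, where $\partial_k=k\cdot\grad$. We apply \eqref{e.split} with $w=u$, and treat its three terms by Lemma~\ref{lem: cacc}, Lemma~\ref{lem: avg}(ii) and Lemma~\ref{lem: avg}(i) respectively. This gives
\begin{equation}\label{e.part1}
\frac1\e\int\big(\zeta(\cdot+\e k)-\zeta\big)e(u)\approx\int_\Omega\big(2p\cdot\grad u+1-|p|^2\big)\partial_k\zeta.
\end{equation}

For the second part let $\beta=z/\e+k\cdot p$, a bounded function. In $\Omega$,
\begin{equation}\label{e.three}
\frac z\e\,a^\e\grad u=-(k\cdot p)\,a^\e\grad u+\beta\,a^\e P+\beta\,a^\e E.
\end{equation}
We multiply by $\grad\zeta$ and integrate over $\Omega$. By \eqref{e.flux} and \eqref{e.strip}, the first term gives $\approx-\int(k\cdot p)\grad u\cdot\grad\zeta$.

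By periodicity $h_\e(\cdot-\e k)-h_\e=-\e k\cdot p+O(\e^2)$. Hence, at points of $\Omega$ with $\rho>|k|\e$,
\[ \beta(x)=-\int_0^1k\cdot E(x-s\e k)\,ds+O(\e), \]
and the segment of integration lies in $\Omega$. The remaining points have volume $O(\e r^{d-1})$. So $\int_{\Omega\cap B_r}\beta^2$ obeys the bound of Lemma~\ref{lem: cacc}, and the third term in \eqref{e.three} gives $\approx0$.

For the second term, $z$ vanishes outside $\Omega$ except where $\rho\leq|k|\e$. With $Y_j=p_j\grad\zeta$, a change of variables and Lemma~\ref{lem: avg}(i) yield
\[ \int_\Omega\frac z\e\,b_j^\e\cdot Y_j\approx\int u\,b_j^\e\cdot\frac{Y_j(\cdot+\e k)-Y_j}{\e}\approx\int u\,\partial_k(p\cdot\grad\zeta)=-\int\partial_ku\;p\cdot\grad\zeta. \]
Here we used $u\lesssim r$ and the bound on $\grad^3\zeta$. By the same lemma, $\int_\Omega(k\cdot p)\,a^\e P\cdot\grad\zeta\approx\int_\Omega(k\cdot p)\,p\cdot\grad\zeta$.

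Collecting these terms and \eqref{e.part1}, we have $\e^{-1}\mathcal D_k(\zeta)\approx\mathcal S[\zeta k]$, where
\[ \mathcal S[X]=\int_\Omega\Big((2p\cdot\grad u+1-|p|^2)I-2p\otimes\grad u-2\grad u\otimes p+2p\otimes p\Big):\grad X. \]
The functional $\mathcal S$ is linear. So Lemma~\ref{lem: discrete}, applied to $k$ and to $-k$, gives
\begin{equation}\label{e.S}
|\mathcal S[X]|\lesssim(\e\ell+M^2/r)r^{d-2}
\end{equation}
for $X=\zeta k$ with $\zeta\geq0$. A test function of scale $r\leq r_0$ is a difference of bounded multiples of nonnegative ones of scale $2r$, and the vectors $k$ span $\real^d$. Thus \eqref{e.S} holds whenever the components of $X$ are bounded multiples of test functions of scale $r$.

Finally take $X=\gamma p$ with $\gamma=\zeta|p|^{-2}$. Since $\grad\cdot p=0$ and $\grad p$ is symmetric, the terms of the integrand which contain $\grad u$ add up to $-2\grad u\cdot\grad(\gamma|p|^2)=-2\grad u\cdot\grad\zeta$. The other terms add up to $\grad\cdot(\gamma(1+|p|^2)p)$. Therefore
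\[ \mathcal S[\gamma p]=2\int_\Omega u\Delta\zeta+\int_\Omega\grad\cdot\big(\zeta(1+|p|^{-2})p\big)=2\int_\Omega v\Delta\zeta+\int_\Omega F[\zeta].\qedhere \]
\end{proof}

\section{The rate of convergence}\label{sec: rate}

\subsection{Averages of the error}
Fix a smooth radial function $\varrho\geq0$ supported in the unit ball, with integral one. For $x_0\in\Gamma_0$ and $0<\sigma\leq r_0/4$ put
\[ \varrho_{x_0,\sigma}(x)=\sigma^{-d}\varrho\Big(\frac{x-x_0+2\sigma\nu(x_0)}{\sigma}\Big),\qquad D(x)=\sigma+|x-x_0|. \]
The next lemma is the standard bound for the Green function. It is the only place where nondegeneracy is used. We recall its proof in Appendix~\ref{sec: A}.

\begin{lem}\label{lem: green}
The solution $\varphi$ of \eqref{e.lin} with $f=\varrho_{x_0,\sigma}$ has a $C^3$ extension to $\Omega'$ with
\[ |\varphi|\lesssim D^{1-d},\qquad|\grad^j\varphi|\lesssim D^{2-d-j}\quad(j=1,2,3). \]
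\end{lem}

\begin{prop}\label{prop: average}
If $x_0\in\Gamma_0$ and $\Lambda_0M\leq\sigma\leq r_0/4$, then
\[ \Big|\int v\,\varrho_{x_0,\sigma}\Big|\lesssim\e\ell\log\frac1\sigma+\frac{M^2}{\sigma}. \]
\end{prop}
\begin{proof}
Let $\varphi$ be as in Lemma~\ref{lem: green}. Let $\theta$ be a fixed smooth cutoff, equal to $1$ within distance $r_0/4$ of $\Gamma_0$ and to $0$ beyond distance $r_0/2$.

\emph{The part away from $\Gamma_0$.} The function $\phi=(1-\theta)\varphi$ on $\Omega_0$ is bounded in $C^2$, is supported away from $\Gamma$, and vanishes on $\partial U$. Hence $\int a^\e\grad u\cdot\grad\phi=\int\grad h\cdot\grad\phi=0$. Apply \eqref{e.flux} with $Y$ equal to $\grad\phi$, cut off in a layer of width $\e$ along $\partial U$. As $u$ is Lipschitz, we get $\int\grad v\cdot\grad\phi=O(\e)$. Since $v=0$ on $\partial U$,
\begin{equation}\label{e.far}
\int_{\Omega_0}v\Delta\phi=O(\e).
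\end{equation}

\emph{The part near $\Gamma_0$.} Let $s_j=2^j\sigma$ for $0\leq j\leq J$, where $J$ is maximal with $s_J\leq r_0/4$. Let $\eta_j$ be the standard cutoff between $B_{s_j/2}(x_0)$ and $B_{s_j}(x_0)$, and let $c_j$ be a value of $\varphi$ on $\partial B_{s_j}(x_0)$. Put
\[ \varphi_0=\eta_0(\varphi-c_0),\qquad\varphi_j=\eta_j(\varphi-c_j)-\eta_{j-1}(\varphi-c_{j-1}). \]
For $j\geq1$ the function $\varphi_j$ is constant in $B_{s_j/4}(x_0)$. By Lemma~\ref{lem: green}, each $\varphi_j$ is $O(s_j^{2-d})$ times a test function of scale $s_j$. The remainder $\theta\varphi-\sum_j\varphi_j$ is bounded in $C^3$, so it is a finite sum of bounded multiples of test functions of scale $r_0$. Summing Proposition~\ref{prop: stat} over the pieces,
\begin{equation}\label{e.near}
\Big|2\int_\Omega v\Delta(\theta\varphi)+\int_\Omega F[\theta\varphi]\Big|\lesssim\e\ell\log\frac1\sigma+\frac{M^2}{\sigma}.
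\end{equation}

\emph{The boundary terms.} On $\Gamma_0$ we have $h=0$ and $p=-\nu$. Integrating \eqref{e.F} by parts,
\[ \int_{\Omega_0}F[\theta\varphi]=-2\int_{\Gamma_0}\varphi+2\int_{\Gamma_0}\varphi=0. \]
Harmonicity of $h$ gives $\partial_{\nu\nu}h=\kappa$ on $\Gamma_0$, and so there
\[ F[\theta\varphi]=2p\cdot\grad\varphi-2\varphi\,\partial_{\nu\nu}h=-2(\partial_\nu\varphi+\kappa\varphi)=0. \]
In the strip $\Sigma=N\cap\{|h|\leq M\}$ we have $|\grad F[\theta\varphi]|\lesssim D^{-d}$, hence $|F[\theta\varphi]|\lesssim MD^{-d}$. Also $\int_\Sigma D^{-d}\lesssim M/\sigma$ and $\Omega\triangle\Omega_0\subset\Sigma$. It follows that
\[ \Big|\int_\Omega F[\theta\varphi]\Big|+\int_{\Omega\setminus\Omega_0}|v\Delta\varphi|\lesssim\frac{M^2}{\sigma}. \]
In $\Omega_0$ we have $-\Delta\varphi=\varrho_{x_0,\sigma}$, which is supported in $\Omega$. Adding \eqref{e.far} and \eqref{e.near} completes the proof.
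\end{proof}

\subsection{From averages to the maximum}
\begin{proof}[Proof of Theorem~\ref{main1}]
By Lemma~\ref{lem: trap}, the first estimate follows from $M\lesssim\e\ell^2$. If this bound fails for every $\delta$, there is a sequence of minimizers along which $\e\to0$, $M\to0$ and $M/(\e\ell^2)\to\infty$. In particular $m/M\to1$. Choose $x_\e\in\Gamma$ with $|h(x_\e)|=m$ and let $x_0$ be the nearest point of $\Gamma_0$. Along a subsequence, locally uniformly in $y\in\real^d$,
\[ \frac{u(x_\e+My)}{M}\to w(y),\qquad\frac{h(x_\e+My)}{M}\to\pm1+y\cdot n, \]
where $n=-\lim\nu(x_0)$. The rescaled period $\e/M$ tends to zero, so $w$ minimizes $J_0$ by (A). By Lemma~\ref{lem: uniform}, $0\in\partial\{w>0\}$.

With the sign $+$, \eqref{e.trap} gives $w\geq(y\cdot n)_+$, and $w-y\cdot n$ is nonnegative and harmonic in the half-space $\{y\cdot n>0\}$. With the sign $-$, it gives $w\leq(y\cdot n)_+$, and $y\cdot n-w$ is nonnegative and superharmonic in that half-space. In either case, if this difference is not identically zero, Hopf's lemma bounds it below by $\tau\,y\cdot n$ near $0$ for some $\tau>0$. That contradicts (B). Hence $w=y\cdot n$ in the half-space, and $v(x_\e+My)/M\to\mp1$ there.

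Fix a large $\Lambda\geq\Lambda_0$ and take $\sigma=\Lambda M$. The rescaled supports of $\varrho_{x_0,\sigma}$ stay in a compact subset of the half-space. So Proposition~\ref{prop: average} gives
\[ (1-o(1))M\leq C\e\ell^2+CM/\Lambda, \]
with $C$ independent of $\Lambda$. For $\Lambda>2C$ this is a contradiction.

For the $L^q$ estimate let $x=x_0-2\sigma\nu(x_0)$ with $\Lambda_0M\leq\sigma\leq r_0/4$. The difference of the radial mollifiers centered at $x$, at scales $s\leq\sigma$ and $s/2$, has the form $\Delta\phi$ with $\phi$ supported in $B_s(x)\subset\Omega$ and $\|\grad^2\phi\|_{L^1}\lesssim1$. By \eqref{e.flux}, $\int v\Delta\phi=O(\e)$. Summing over dyadic scales down to $\e$, and using the Lipschitz bound at the last one, we get $v(x)=\int v\varrho_{x_0,\sigma}+O(\e\ell)$. Thus
\[ |v(x)|\lesssim\e\ell\log\frac1\sigma+\frac{M^2}{\sigma}. \]
At distance more than $r_0/2$ from $\Gamma_0$ we then have $|v|\lesssim\e\ell$, by the maximum principle as in Lemma~\ref{lem: trap}. In the remaining strip, of width $O(M)$, we have $|u-u_0|\leq M$. Integrating, $\|u-u_0\|_{L^q}\leq C_q(\e\ell+\ell M^{1+1/q})\leq C_q\e\ell$.
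\end{proof}

\section{A Laminar Medium in Which the Rate Is Attained}\label{sec: example}

We now prove Theorem~\ref{main2}. By Schwarz symmetrization $u_0=(-\log|x|)_+$ is the only minimizer of $J_0$. Here $h=-\log|x|$ and $\kappa=1$, so Theorem~\ref{main1} applies and gives $M\lesssim\e\ell^2$. Since $m\lesssim d_H(\Gamma,\Gamma_0)$ and $M=m+C_0\e$, it is enough to show that $M\geq c\e\ell^2$.

Extend $u$ by $1$ inside the disc. Steiner symmetrization in $x_1$ does not increase $J_\e$, because $Q$ depends only on $x_2$. So we may choose a minimizer $u$ which is even in $x_1$ and nonincreasing in $|x_1|$. We work near the point $x_*=(0,-1)$, where $\grad h=e_2$. By \eqref{e.trap} and the gradient estimate for harmonic functions,
\begin{equation}\label{e.gradv}
|\grad(u-u_0)|\lesssim\frac{M}{M+|h|}\quad\text{in }B_{1/2}(x_*).
\end{equation}
From \cite{AC} we use that, for $y\in\Gamma$ and small $r$, the set $\{u=0\}$ fills a fixed fraction of $B_r(y)$ and $\mu(B_r(y))\geq cr$.

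\subsection{A conservation law}
Let $W$ be the periodic function with $W'=1-Q^2$ and $\min W=0$. It is Lipschitz and not identically zero. Inner variations in the direction $e_1$ do not affect $Q$. They show that the field
\[ \big((\partial_2u)^2-(\partial_1u)^2+(Q^\e)^2\one_\Omega,\ -2\partial_1u\,\partial_2u\big) \]
is divergence free. In $B_{1/2}(x_*)$ we write it as $(\partial_2\Psi,-\partial_1\Psi)$, with $\Psi$ Lipschitz and $\Psi=0$ on $\{h<-M\}$. The gradient of $\Psi$ vanishes a.e.\ on $\{u=0\}$. A point of $\{u=0\}\cap B_{1/3}(x_*)$ is joined to $\{h<-M\}$ by a short horizontal segment in $\{u=0\}$. Hence $\Psi=0$ a.e.\ on that set. By the density estimate, $\Psi=0$ on $\Gamma\cap B_{1/3}(x_*)$.

Define the Lipschitz function $H=\Psi+\e W(x_2/\e)-2u$. In $\Omega$,
\begin{equation}\label{e.hopf}
\partial_2H+i\partial_1H=(\partial_2u-1+i\partial_1u)^2.
\end{equation}
The right side is holomorphic, being a Hopf differential. So $H$ is harmonic in $\Omega$, and $H=\e W(x_2/\e)$ on $\Gamma\cap B_{1/3}(x_*)$.

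The same construction for $u_0$ gives a harmonic function $H_0$. It satisfies \eqref{e.hopf} with $h$ in place of $u$ on both sides of $\Gamma_0$, and vanishes on $\Gamma_0$. In particular $|\grad H_0|\lesssim|x-x_*|^2$. Put $V=H-H_0$. Then
\begin{equation}\label{e.Vbdry}
V=\e W(x_2/\e)+O\big(M(|x-x_*|+M)^2\big)\quad\text{on }\Gamma\cap B_{1/3}(x_*).
\end{equation}
The function $V$ is Lipschitz, and $|\grad V|\lesssim|\grad v|$ in $\Omega$. Integrating \eqref{e.gradv} along radii from the strip $\{|h|\leq M\}$, we find
\begin{equation}\label{e.Vsup}
|V|\lesssim M\ell\quad\text{in }(\Omega\cup\Omega_0)\cap B_{1/8}(x_*).
\end{equation}

Identify $\real^2$ with $\mathbb C$. The M\"obius map $\xi=2(x+i)/(1+ix)$ sends the unit disc to the upper half-plane and $x_*$ to $0$. The point $\xi=it$ corresponds to $x(t)=(0,-\frac{2-t}{2+t})$. We abbreviate $V(t)=V(x(t))$ and $v(t)=v(x(t))$. On the axis $\partial_1u=0$ and $\partial_2h-1=t+O(t^2)$. So \eqref{e.hopf} and \eqref{e.gradv} give
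\begin{equation}\label{e.ode}
V'(t)=2t\,v'(t)+O\Big(Mt+\frac{M^2}{t^2}\Big),\qquad|v'(t)|\lesssim\frac Mt\qquad(CM\leq t\leq\tfrac1{10}).
\end{equation}

\subsection{The terrace}
Close to $x_*$, minimality keeps the free boundary near the zeros of $W$. The following consequence is all we need.

\begin{lem}\label{lem: terrace}
There is $t_0$, comparable to $\e^{1/2}$, with $V(t_0)\leq C\e^{3/2}\ell^5$.
\end{lem}
\begin{proof}
Choose $y_0$ with $|y_0+1|\leq\e$ and $W(y_0/\e)=0$, and choose $s\in\e\mathbb N$ with $\e^{1/2}\leq s\leq2\e^{1/2}$. Let $\lambda=x_2-y_0$, let $K$ be the square $\{|x_1|<s,\ |\lambda|<s\}$, and let $T$ be its top side. On the square of twice the size $|h-\lambda|\lesssim\e$, so $(\lambda-A)_+\leq u\leq(\lambda+A)_+$ with $A=C\e\ell^2$. Hence, on $\overline K$,
\[ |u-\lambda_+|\leq A,\qquad|\grad(u-\lambda_+)|\lesssim\frac A{A+|\lambda|}. \]
Let
\[ \psi=\Big(1-\frac{\dist(x,\partial K)}{A+|\lambda|}\Big)_+,\qquad w=\psi\,(u-\lambda_+). \]
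The slice of $\{\psi>0\}$ at height $\lambda$ has length $O(A+|\lambda|)$, and on it $|\grad w|\lesssim A/(A+|\lambda|)$. So $\int_K|\grad w|^2\lesssim A^2\ell$. The competitor $\lambda_++w$ equals $u$ on $\partial K$, and its positivity set differs from $K^+=K\cap\{\lambda>0\}$ by a set of area $O(A^2)$. As $s$ is a multiple of the period, $\int_{K^+}(1+(Q^\e)^2)=4s^2$. Therefore
\[ \int_Ke(u)\leq4s^2+2\int_{K^+}\partial_2w+CA^2\ell\leq2\int_Tu+CA^2\ell. \]

Now $\partial_2\Psi\leq e(u)$, and $\Psi=0$ on the bottom side of $K$. Also $W(x_2/\e)=0$ on $T$. It follows that $\int_TH\leq CA^2\ell$. By \eqref{e.hopf}, $|\grad H|\lesssim A^2/s^2$ on $T$. So at the midpoint $x(t_0)$ of $T$ we have $H\leq CA^2\ell/s$, while $|H_0|\lesssim s^3$.
\end{proof}

\subsection{The steps}
Farther from $x_*$ the free boundary has to cross many layers, and this forces $W$ to be positive on a definite part of it.

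\begin{lem}\label{lem: steps}
For $\e^{1/4}\leq t\leq\e^{1/8}$ and $\e$ small, $\dfrac{V(t)}{t}-\dfrac{V(2t)}{2t}\geq c\e$.
\end{lem}
\begin{proof}
Let $\Phi(\xi)$ be the function
\[ \frac1{2\pi}\log\frac{|\xi+i|}{|\xi-i|}-\frac1{4\pi}\log\frac{|\xi+2i|}{|\xi-2i|}, \]
convolved with a radial mollifier of radius $\frac18$. It is smooth, odd in $\xi_2$, and harmonic and $O(|\xi|^{-3})$ near infinity. So $\Phi/\xi_2$ is smooth, and its derivatives of order $j$ are $O((1+|\xi|)^{-4-j})$. On the real axis it equals $3/(\pi(\xi_1^2+1)(\xi_1^2+4))$. Hence $\Phi/\xi_2\geq c(1+|\xi|)^{-4}$ in a strip $|\xi_2|\leq c$.

Let $\vartheta\geq0$ be a fixed cutoff supported in $B_{1/8}(x_*)$ and equal to $1$ near $x_*$. Put
\[ \eta(x)=\vartheta(x)\,\frac{\Phi(\xi(x)/t)}{t\,h(x)}. \]
The quotient $\xi_2/h$ is smooth and positive near $x_*$, and $M\ll t$. Thus $\eta\geq0$ on $\Gamma$, $\eta\geq ct^{-2}$ on $\Gamma\cap B_{2t}(x_*)$, and
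\begin{equation}\label{e.eta}
|\grad^j\eta|\lesssim t^2(t+|x-x_*|)^{-4-j}\qquad(j=0,1,2).
\end{equation}

Since $V$ is harmonic in $\Omega$ and $u\eta\in H^1_0(\Omega)$, we have $\int\grad V\cdot\grad(u\eta)=0$. Integrating by parts,
\begin{equation}\label{e.green}
\int V\eta\,d\mu=-\int V\,(2\grad u\cdot\grad\eta+u\Delta\eta).
\end{equation}
We replace $u$ by $u_0$ on the right. By \eqref{e.gradv}, \eqref{e.Vsup} and \eqref{e.eta} the error is $O(M^2\ell^2/t^2)$. The right side becomes $-\int_{\Omega_0}V\Delta(h\eta)$. The terms with derivatives of $\vartheta$ contribute $O(M\ell t^2)$. The rest equals $V(t)/t-V(2t)/(2t)$, by conformal invariance and the mean value property. In our range of $t$ both errors are $o(\e)$.

By \eqref{e.Vbdry}, \eqref{e.eta} and \eqref{e.strip}, the left side of \eqref{e.green} equals
\[ \e\int W(x_2/\e)\,\eta\,d\mu+O(Mt), \]
and $Mt=o(\e)$. There are at least $ct^2/\e$ heights $y\in[-1+t^2/16,-1+t^2/8]$, spaced $\e$ apart, at which $W(y/\e)=\max W$. For each of them, since $t^2\gg M$, we have $u(0,y)>0$ and $u(3t/4,y)=0$. So $\Gamma\cap B_t(x_*)$ contains a point at height $y$. The balls of radius $c\e$ around these points are disjoint. Each has $\mu$-measure at least $c\e$, and on each $W(x_2/\e)\geq c$. As $W\geq0$ everywhere, $\int W(x_2/\e)\eta\,d\mu\geq c$.
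\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
On the interval $I=[\e^{1/4},2\e^{1/8}]$ define $q(t)=(V(t)-V(t_0))/t$. Integrating \eqref{e.ode} from $t_0$ gives $|q|\lesssim M$ on $I$. Dividing \eqref{e.ode} by $t$,
\[ q'+\frac qt=2v'+O\Big(M+\frac{M^2}{t^3}\Big). \]
Since $|v|\leq M$, it follows that
\begin{equation}\label{e.qint}
\Big|\int_{t_1}^{t_2}q(t)\,\frac{dt}t\Big|\lesssim M\qquad\text{for all }t_1,t_2\in I.
\end{equation}
On the other hand, Lemmas~\ref{lem: terrace} and \ref{lem: steps} show that, for $\e^{1/4}\leq t\leq\e^{1/8}$,
\[ q(t)-q(2t)\geq c\e-\frac{V(t_0)}{2t}\geq c\e-C\e^{5/4}\ell^5\geq\frac c2\,\e. \]
Let $n$ be the largest integer with $2^n\leq\e^{-1/16}$, and let $t_1=\e^{1/4}$. Then $q(t)-q(2^nt)\geq cn\e$ for $t_1\leq t\leq2^nt_1$, and so
\[ \int_{t_1}^{2^nt_1}q\,\frac{dt}t-\int_{2^nt_1}^{4^nt_1}q\,\frac{dt}t\geq cn^2\e. \]
Since $n\geq c\ell$, \eqref{e.qint} gives $M\geq c\e\ell^2$.
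\end{proof}

\appendix
\section{}\label{sec: A}

\subsection{Uniform estimates}
\begin{proof}[Proof of Lemma~\ref{lem: uniform}]
\emph{Lower bound.} Suppose that $u\leq\tau r$ in $B_r(y)$. Compare $u$ with $\min\{u,\tau r\phi\}$, where $\phi=0$ in $B_{r/2}(y)$ and $\phi=1$ on $\partial B_r(y)$. This gives $|\Omega\cap B_{r/2}(y)|\lesssim\tau^2r^d$. The local maximum principle for subsolutions then gives $u\leq C\tau^2r\leq\tau r/4$ in $B_{r/4}(y)$, if $\tau$ is a small constant. Iterating, $u(y)=0$. This proves the bound for $y\in\Omega$, and by continuity for $y\in\overline\Omega$.

\emph{Lipschitz bound.} Let $y\in\Gamma$ and $B_{2r}(y)\subset U$, and rescale so that $r=1$. Let $f\geq u$ be the $L$-harmonic replacement of $u$ in $B_2(y)$. Minimality and the Poincar\'e inequality give $\|u-f\|_{L^2}\leq C$. By the Harnack inequality, $f$ is comparable to $A=f(y)$ in $B_{3/2}(y)$. The function $u/(1+A)$ satisfies a uniform H\"older estimate in $B_1(y)$, by \cite{GG}, and vanishes at $y$. So $f-u\geq cA-C$ on a ball of fixed radius, whence $A\leq C$. Undoing the scaling, $u\lesssim\rho$. The interior and boundary gradient estimates of \cite{AL} now give $|\grad u|\leq C$. Testing $\mu$ with a cutoff gives $\mu(B_r)\lesssim r^{d-1}$.

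\emph{Strip estimate.} It suffices to consider small balls centered on $\Gamma$. Let $\phi$ be the standard cutoff between $B_{2r}$ and $B_{3r}$. The competitor $(u-s\phi)_+$ increases the gradient term of the energy by at most $Csr^{d-1}$, for $s\lesssim r$. Hence $|B_{2r}\cap\{0<u\leq s\}|\lesssim sr^{d-1}$. By the two previous steps, each ball of radius $s$ centered on $\Gamma$ contains a ball of radius $cs$ lying in $\{0<u\leq Cs\}$. A covering argument finishes the proof.
\end{proof}

\subsection{The Green function of the linearized problem}
\begin{proof}[Proof of Lemma~\ref{lem: green}]
The two boundary conditions in \eqref{e.lin} are imposed on different components of $\partial\Omega_0$. By nondegeneracy and the Fredholm alternative the problem is uniquely solvable, and the usual $W^{1,q}$ and Schauder estimates hold \cite{ADN}.

Let $Y$ be a vector field with $|Y|\leq1$, supported in $B_s(y)\cap\Omega_0$. Let $\psi$ vanish on $\partial U$ and solve
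\[ \int_{\Omega_0}\grad\psi\cdot\grad\phi+\int_{\Gamma_0}\kappa\psi\phi=\int_{\Omega_0}Y\cdot\grad\phi \]
for all $\phi$ vanishing on $\partial U$. Then $\|\psi\|_{W^{1,q}}\leq C_qs^{d/q}$ for $1<q<\infty$. Consider the intersection of $\Omega_0$ with any ball of radius $s$ centered in $\overline{\Omega_0}$. Sobolev's inequality with $q<d$ bounds the mean of $|\psi|$ on it by $Cs$, and Morrey's inequality with $q>d$ bounds the oscillation by $Cs$. So $|\psi|\lesssim s$, and $\int Y\cdot\grad\varphi=\int\varrho_{x_0,\sigma}\psi=O(s)$. We conclude that
\[ \int_{B_s(y)\cap\Omega_0}|\grad\varphi|\lesssim s\qquad\text{for all }y\text{ and }s. \]
By the Poincar\'e inequality on dyadic balls, the mean of $|\varphi|$ on $B_s(y)\cap\Omega_0$ is $O(s^{1-d})$ for $y\in\overline{\Omega_0}$ and $s\lesssim1$.

Now take $s=cD(y)$ and apply the local Schauder estimates in $B_s(y)$. Near $\partial U$ we have $D\geq c$ and we apply them to $\varphi$ itself. Elsewhere we apply them to $\varphi$ minus its mean, which produces a term $O(s^{1-d})$ in the Robin condition. The source is present only when $s$ is comparable to $\sigma$. This gives the stated bounds in $\Omega_0$. Finally, extend $\varphi$ across $\Gamma_0$ by a third order reflection along the normals. Such a reflection preserves constants and changes $D$ by a bounded factor, so it preserves the bounds.
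\end{proof}

\end{document}
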